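\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\E}{\mathsf E}
\newcommand{\Pp}{\mathsf P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Bc}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Burgers equation at all mean velocities]{Global solutions of the Burgers equation at all mean velocities and jumps of the thermodynamic limit for directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For the viscous Burgers equation on the line with random kick forcing, Bakhtin and Li proved a One Force -- One Solution principle at each fixed mean velocity. Our first aim is to describe all global solutions in a typical realization of the forcing. Under the same assumptions, we show that every velocity carries either one global solution or exactly a segment of them, spanned by two extreme ones. The principle holds simultaneously for all velocities of the first kind.

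Our second aim is to show that velocities of the second kind exist. For Gaussian forcing with nonnegative compactly supported covariance, the global solution is a pure jump function of the mean velocity, so the principle fails on a countable dense set. The proof rests on a superdiffusive coalescence estimate for the associated directed polymers. It also shows that there are no bi-infinite polymer measures. No exact solvability is used.
\end{abstract}
\maketitle

\section{Introduction. The Burgers equation}

This paper concerns the long-term behavior of the equation
\begin{equation}\label{eq:burgers}
\partial_tu+u\,\partial_xu=\varkappa\,\partial_{xx}u+f,\qquad x\in\R,
\end{equation}
with viscosity $\varkappa>0$ and a space-time stationary random force $f$. The dynamics conserves the mean velocity. The One Force -- One Solution principle (1F1S) says that the mean velocity and the history of the force determine a unique solution defined for all times, and that this solution attracts those started in the remote past.

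On the circle, the theory goes back to \cite{Sin91} and \cite{EKMS00}. On the line, 1F1S was proved for zero viscosity in \cite{BCK14} and \cite{Bak16}, and for positive viscosity and kick forcing by Bakhtin and Li \cite{BL19}. Forcing that is white in time was treated in \cite{DGR21} and \cite{Li26}. In these works the velocity $v$ is fixed first, and the conclusion holds off a null set that depends on~$v$.

All velocities were considered at once in \cite{JR20} for lattice polymers and in \cite{JRS22} for the KPZ equation. In the latter case 1F1S holds outside an at most countable random set of velocities, and at an exceptional velocity all solutions lie between a smallest and a largest one. Two questions remain.

The first is whether there are further extreme solutions between these two. At zero temperature there are none in solvable models \cite{Cou11}, \cite{BBS26}, \cite{RS26}, and a proof that there are no three geodesics with a common direction in non-solvable corner growth models appeared in \cite{CGM26}. At positive temperature, \cite{JRS26} records the question as open even for solvable models.

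The second is whether exceptional velocities exist. At positive temperature this has been proved for the inverse-gamma polymer \cite{BFS25} and the KPZ equation \cite{GRSS25}, in both cases from an explicit formula for the joint law of the solutions. We know of no such result for a non-solvable model. The answer depends on the force, since there are no exceptional velocities for $f\equiv0$.

We answer both questions for the model of \cite{BL19}. Under the assumptions of that paper, there is never a third extreme solution, and this yields a list of all global solutions. For Gaussian forcing with nonnegative compactly supported covariance, the exceptional velocities are dense, and the jumps at these velocities account for the entire dependence of the solution on~$v$. We expect the second result to hold for every nonconstant forcing with finite range of dependence, but we prove it only for this Gaussian class.

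The first result comes from an area estimate. At a given space-time point, the velocities and growth rates of the solutions trace a convex curve. The arc corresponding to a velocity interval of length $\eps$ typically encloses area $O(\eps^2)$, which is too little to accommodate a triangle at a single velocity. For the second result, we show that a smooth dependence on $v$ would force polymers to coalesce no faster than diffusing particles do, and then we prove that they coalesce faster.

Section~\ref{sec:setting} describes the model. The results for the Burgers equation are stated in Section~\ref{sec:main} and those for polymers in Section~\ref{sec:polymers}. The remaining sections contain the proofs.

\section{The setting. Kick forcing}\label{sec:setting}

The force is $f(t,x)=\sum_{n\in\Z}F_n'(x)\delta_n(t)$. We take $\varkappa=1/2$; other viscosities reduce to this one by rescaling $x$ and $F$. Let $g_s$ be the centered Gaussian density with variance $s$, and let $g=g_1$. For integers $m<n$, the partition function is
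\begin{equation}\label{eq:Z}
Z^{m,n}(y,x)=\int\prod_{k=m}^{n-1}g(\gamma_{k+1}-\gamma_k)e^{-F_k(\gamma_k)}\,d\gamma_{m+1}\dots d\gamma_{n-1},
\end{equation}
where $\gamma_m=y$ and $\gamma_n=x$. For $t\in(n-1,n]$, we define $Z^{m,t}$ by replacing the last factor $g$ with $g_{t-n+1}$. A \emph{solution} on a time interval is a finite function $Z\ge0$ such that
\[
Z(t,x)=\int Z(m,y)Z^{m,t}(y,x)\,dy
\]
for all integers $m$ and all $t>m$ in that interval. It is \emph{global} if the interval is $\R$, and \emph{ancient} if the interval is $(-\infty,n]$. The \emph{velocity} $u=-\partial_x\ln Z$ of a positive solution solves \eqref{eq:burgers} and determines $Z$ up to a constant factor.

Let $\HH'$ consist of the derivatives $w=W'$ of locally Lipschitz functions with $\liminf_{|x|\to\infty}W(x)/|x|>-\infty$. We write $w\in\HH'(v,v)$ if $W(x)/x\to v$ as $|x|\to\infty$. We denote by $\Psi^{m,n}w$ the velocity at time $n$ of the solution with $Z(m,\cdot)=e^{-W}$. The set $\DD(v)\subset\HH'$ is defined by
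\begin{align*}
&\lim_{x\to-\infty}W(x)/x=v,\quad \liminf_{x\to+\infty}W(x)/x>-v &&\text{if } v>0,\\
&\lim_{x\to+\infty}W(x)/x=v,\quad \limsup_{x\to-\infty}W(x)/x<-v &&\text{if } v<0,\\
&\liminf_{|x|\to\infty}W(x)/|x|\ge0 &&\text{if } v=0.
\end{align*}

The point-to-point polymer measure has density proportional to the integrand in \eqref{eq:Z}. A \emph{polymer measure with endpoint $(n,x)$} is a law of a path $(\gamma_m)_{m\le n}$ with $\gamma_n=x$ such that, given $(\gamma_j)_{j\le m}$, the rest of the path follows the point-to-point measure. The \emph{slope} of a path is $\lim_{N\to-\infty}\gamma_N/N$.

A positive solution $Z$ defines a backward Markov chain started at $(t,x)$, in which $\gamma_m$ has density $Z(m,\cdot)Z^{m,t}(\cdot,x)/Z(t,x)$ and the path between $m$ and $t$ is a point-to-point polymer. We write $\mu^Z_{t,x}$ for its law and $\langle\cdot\rangle^Z_{t,x}$ for its expectation. For any other solution $V$,
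\begin{equation}\label{eq:mart}
(V/Z)(t,x)=\big\langle (V/Z)(m,\gamma_m)\big\rangle^Z_{t,x},
\end{equation}
so $V/Z$ is a martingale along the chain.

\subsection{Assumptions on the forcing}
As in \cite{BL19}, the field $F$ is stationary in space and time, the probability space is complete, and we always assume the following.
\begin{enumerate}[({A}1)]
\item The spatial shifts are ergodic.
\item The processes $F_n$, $n\in\Z$, are i.i.d.
\item Each $F_n$ is continuously differentiable.
\item $\E e^{-F_0(0)}<\infty$.
\item $\E\exp(\eta\max_{[0,1]}|F_0|)<\infty$ for some $\eta>0$.
\end{enumerate}
Then $F_n(x)=o(|x|)$ almost surely. For every deterministic sequence $\ell$, the field $F^\ell_n(x)=F_n(x+\ell_n)$ has the law of $F$. The case $\ell_n=vn$ is called a shear. Some of our results use the following stronger assumption.
\begin{enumerate}
\item[(G)] The $F_n$ are i.i.d.\ centered stationary Gaussian processes whose covariance $R\in C^4$ is nonnegative, vanishes outside $[-r,r]$, and has $\rho=\int R>0$.
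\end{enumerate}

We rely on the following theorem. It collects Theorems 3.1, 3.2, 4.2, 11.1 and 11.2 and the construction in Section 11.2 of \cite{BL19}.

\begin{theorem}[Bakhtin--Li]\label{thm:BL}
Fix $v\in\R$. With probability one, there is a positive global solution $Z_v$ with $Z_v(0,0)=1$ and velocity $u_v$ such that, for all $(n,x)\in\Z\times\R$:
\begin{enumerate}[\rm(a)]
\item $u_v(n,\cdot)\in\HH'(v,v)$;
\item for all $w\in\DD(v)$, $\Psi^{m,n}w\to u_v(n,\cdot)$ locally uniformly as $m\to-\infty$;
\item if $y_N/N\to v$ as $N\to-\infty$, then $Z^{N,n}(y_N,x)/Z^{N,0}(y_N,0)\to Z_v(n,x)$;
\item $\mu^{Z_v}_{n,x}$ is the only polymer measure with endpoint $(n,x)$ that is concentrated on paths of slope $v$.
\end{enumerate}
\end{theorem}

By (c), these solutions are covariant under shifts and shears.

\section{Main results}\label{sec:main}

Our first theorem needs only (A1)--(A5).

\begin{theorem}\label{thm:all}
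With probability one, there are positive global solutions $Z_{v-},Z_{v+}$, $v\in\R$, equal to $1$ at $(0,0)$ and with velocities $u_{v\pm}$, such that the following holds.
\begin{enumerate}[\rm1.]
\item For all $v$ and $n$, $u_{v\pm}(n,\cdot)\in\HH'(v,v)$. The functions $v\mapsto u_{v\pm}(n,x)$ are the right- and left-continuous versions of one strictly increasing function. The set $\Ec=\{v:Z_{v-}\ne Z_{v+}\}$ is at most countable, and $u_{v-}<u_{v+}$ everywhere if $v\in\Ec$.
\item For every $v$, the global solutions of the Burgers equation with values in $\HH'(v,v)$ are exactly the velocities of
\[
\alpha Z_{v-}+(1-\alpha)Z_{v+},\qquad \alpha\in[0,1].
\]
\item For every $v$ and $w\in\DD(v)$, every sequence of times $m\to-\infty$ has a subsequence along which $\Psi^{m,n}w$ converges, locally uniformly and for all $n$, to one of the solutions in part~2. In particular, 1F1S holds for all $v\notin\Ec$ simultaneously.
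\item Every positive global solution equals $\int Z_{v-}\,\nu_-(dv)+\int Z_{v+}\,\nu_+(dv)$ for some finite measures $\nu_\pm$.
\end{enumerate}
For each fixed $v$, almost surely $Z_{v-}=Z_{v+}=Z_v$.
\end{theorem}

The second theorem shows that the exceptional set cannot be removed.

\begin{theorem}\label{thm:jump}
Assume {\rm(G)}. For each $(n,x)\in\Z\times\R$, with probability one,
\[
u_{b+}(n,x)-u_{a+}(n,x)=\sum_{v\in\Ec\cap(a,b]}\big(u_{v+}(n,x)-u_{v-}(n,x)\big)\quad\text{for all }a<b.
\]
In particular, $\Ec$ is almost surely countably infinite and dense in $\R$.
\end{theorem}

Theorem~\ref{thm:all} is proved in Sections~\ref{sec:all} and~\ref{sec:third}, and Theorem~\ref{thm:jump} in Section~\ref{sec:jump}.

\section{Directed polymers}\label{sec:polymers}

The polymer counterpart of Theorem~\ref{thm:all} lists all infinite volume Gibbs measures with a given endpoint. For this model, it settles the question from \cite{JRS26} mentioned in the introduction.

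\begin{theorem}\label{thm:gibbs}
With probability one, for all $(n,x)$, every polymer measure with endpoint $(n,x)$ is a mixture of the measures $\mu^{Z_{v\pm}}_{n,x}$, $v\in\R$. For every $v$, those concentrated on paths of slope $v$ are exactly the convex combinations of $\mu^{Z_{v-}}_{n,x}$ and $\mu^{Z_{v+}}_{n,x}$.
\end{theorem}

The main estimate behind Theorem~\ref{thm:jump} counts polymers that have failed to merge. Let $Z$ be the solution with $Z(0,\cdot)\equiv1$, and let $t$ and $n\ge2t$ be positive integers. Denote by $\pi_x$ the law of $\gamma_{n-t}$ under $\mu^Z_{n,x}$. We call $x$ and $x'$ \emph{separated} if
\[
\int\min(\pi_x,\pi_{x'})\le e^{-\ln^2t}.
\]

\begin{theorem}\label{thm:coal}
Assume {\rm(G)}. For every $p$ there is $C_p$ such that, for all $t$ and $n\ge2t$, the probability that $[0,t]$ contains at least $t^{0.49}$ pairwise separated points is at most $C_pt^{-p}$.
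\end{theorem}

Without forcing there are about $t^{1/2}/\ln t$ such points. KPZ scaling predicts $t^{1/3}$, and coalescence on the corresponding scale is known for the inverse-gamma polymer \cite{RSS24}. Our exponent is thus not optimal, but all we need is that it is below $1/2$. For non-solvable first passage percolation, polynomial coalescence with a small exponent was obtained in \cite{DEP24}. Gaussian shifts were used to prove superdiffusivity of a single polymer in \cite{Pet00}, and they are one of our tools as well.

A \emph{bi-infinite polymer measure} is a law of $(\gamma_n)_{n\in\Z}$ under which every finite piece of the path, given the rest, follows the point-to-point measure.

\begin{theorem}\label{thm:bi}
Assume {\rm(G)}. With probability one, there is no bi-infinite polymer measure.
\end{theorem}

This was known for the inverse-gamma polymer \cite{BS22}. At zero temperature, absence of bigeodesics in planar first passage percolation with general weights is the subject of the preprint \cite{OAI26}. We prove Theorem~\ref{thm:coal} in Section~\ref{sec:coal} and Theorem~\ref{thm:bi} in Section~\ref{sec:bi}.

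\section{Monotonicity and compactness}\label{sec:mono}

The Gaussian kernel is strictly totally positive of every order. By the composition formula \cite{Kar68}, so is $Z^{m,t}(y,x)$. In particular, for $x<x'$ the ratio of the densities of $\gamma_m$ under $\mu^Z_{t,x'}$ and $\mu^Z_{t,x}$ is increasing, so these laws are stochastically ordered.

We write $Z\preceq Z'$ if $u\le u'$, that is, if $Z/Z'$ is nondecreasing in $x$. For $N<0$, let $Z^N_v(t,x)=Z^{N,t}(vN,x)$. Its velocity $u^N_v$ is strictly increasing in $v$.

\begin{lemma}\label{lem:order}
Let $Z,Z'$ be positive solutions for $t\ge m$, with $Z/Z'$ nondecreasing at time $m$. Then $u\le u'$ for $t>m$, and the inequality is strict everywhere unless $Z/Z'$ is constant at time $m$. The supremum and infimum of $Z/Z'$ over $x$ do not depend on $t$.
\end{lemma}

\begin{proof}
It suffices to consider $t=m+s$ with $s\in(0,1]$. The law of $\gamma_m$ under $\mu^{Z'}_{t,x}$ is the tilt by $e^{xy/s}$ of a fixed measure with full support. By \eqref{eq:mart}, $s\,\partial_x(Z/Z')$ is the covariance of $(Z/Z')(m,\gamma_m)$ and $\gamma_m$, which gives the first claim. As $x\to+\infty$ this law escapes to $+\infty$, so the supremum is preserved. For the infimum, apply the same argument to $Z'/Z$ as $x\to-\infty$.
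\end{proof}

\begin{lemma}\label{lem:compact}
{\rm1.} If solutions $Z^k$ converge pointwise at times $m$ and $m+1$ to a solution $Z$, then they converge with all $x$-derivatives, locally uniformly on $(m,m+1]\times\R$.

{\rm2.} Let $Z^k$ be positive solutions defined from times $N_k\to-\infty$ on, with $Z^k(0,0)=1$. If their velocities are eventually bounded on each compact subset of $\Z\times\R$, then a subsequence converges to a positive global solution.
\end{lemma}

\begin{proof}
By Scheff\'e's lemma, $Z^k(m,\cdot)e^{-F_m}g(A-\cdot)$ converges in $L^1$ for every $A$. For $(s,x)$ in a compact subset of $(0,1]\times\R$, each $x$-derivative of $g_s(x-y)$ is bounded by $C(g(A-y)+g(-A-y))$ with $A$ large. This proves part~1.

For part 2, pass to a subsequence along which $Z^k(m,\cdot)/Z^k(m,0)$ converges locally uniformly to some $\psi_m>0$ for every $m$. The identity
\[
\big\langle e^{a(\gamma_m-x)}\big\rangle^{Z^k}_{m+1,x}=e^{a^2/2}Z^k(m+1,x+a)/Z^k(m+1,x)
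\]
shows that the one-step laws are tight. Hence $Z^k(m+1,x)/Z^k(m,0)$ converges to $\int\psi_m(y)e^{-F_m(y)}g(x-y)\,dy\in(0,\infty)$, and the claim follows.
\end{proof}

\section{Global solutions for all velocities}\label{sec:all}

The construction of $Z_{v\pm}$ by monotone limits follows \cite{JR20} and \cite{JRS22}. We work on an event where Theorem~\ref{thm:BL} holds for all rational velocities $q$. By (c), $u_q$ is nondecreasing in $q$, and by (a) and Lemma~\ref{lem:order} it is strictly increasing. Since the law of $u_q(n,0)-q$ does not depend on $q$, we may also assume that $u_q(n,0)\to\pm\infty$ as $q\to\pm\infty$.

By Lemma~\ref{lem:compact}, the limits
\[
Z_{v-}=\lim_{q\uparrow v}Z_q,\qquad Z_{v+}=\lim_{q\downarrow v}Z_q
\]
exist and are positive global solutions. Their velocities are squeezed between those of nearby $Z_q$, so they lie in $\HH'(v,v)$. If $Z_{v-}\ne Z_{v+}$, the two are not proportional at any early time, so $u_{v-}<u_{v+}$ everywhere by Lemma~\ref{lem:order}. Thus $\Ec$ is the set of jumps of $v\mapsto u_{v+}(0,0)$. This proves part~1 of Theorem~\ref{thm:all}.

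For a positive ancient solution $Z$, the measures $\mu^Z_{t,x}$ have the same null tail events. We call $Z$ \emph{$v$-directed} if they are concentrated on paths of slope $v$.

\begin{lemma}\label{lem:dir}
Let $Z$ be a positive ancient solution. Then $\mu^Z_{t,x}$-almost every path has a finite slope. For every $v$, the following are equivalent: {\rm(i)} $Z$ is $v$-directed; {\rm(ii)} $Z_{v-}\preceq Z\preceq Z_{v+}$; {\rm(iii)} $u(n,\cdot)\in\HH'(v,v)$ for all $n$ in its domain.
\end{lemma}

\begin{proof}
We first show that, for rational $q$,
\begin{equation}\label{eq:claim}
\limsup_{N\to-\infty}\gamma_N/N>q\ \text{ a.s.}\quad\Longrightarrow\quad Z_q\preceq Z .
\end{equation}
For $K'<K<\min(n,0)$, let $\tilde Z(n,x)$ be the contribution to $Z(n,x)$ of paths with $\gamma_N/N>q$ for some $N\in[K',K]$. Decompose according to the smallest such $N$. The path is unrestricted after that time, so $\tilde Z$ is a mixture of solutions $Z^N_v$ with $v>q$ and $N\le K$. Hence, for $x<x'$,
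\[
\tilde Z(n,x')/\tilde Z(n,x)\le\sup_{N\le K}Z^N_q(n,x')/Z^N_q(n,x).
\]
Letting $K'\to-\infty$ and then $K\to-\infty$ gives \eqref{eq:claim}. In the same way, $\liminf\gamma_N/N<q$ a.s.\ implies $Z\preceq Z_q$. In particular, (i) implies (ii). Clearly (ii) implies (iii).

If $E$ is a non-null tail event, then $Z^E(t,x)=Z(t,x)\mu^Z_{t,x}(E)$ is a positive solution whose polymer is that of $Z$ conditioned on $E$. The event that $\liminf\gamma_N/N<q_1<q_2<\limsup\gamma_N/N$ is null, since otherwise $Z_{q_2}\preceq Z^E\preceq Z_{q_1}$. Infinite slopes are null since $u_q(n,0)\to\pm\infty$.

Finally, assume (iii), and suppose that the event $E$ that the slope exceeds a rational $q>v$ is not null. Then $Z_q\preceq Z^E$, so $Z(n,x)\ge Z^E(n,x)\ge cZ_q(n,x)$ for $x<0$. This contradicts (iii) as $x\to-\infty$. Slopes below $v$ are excluded in the same way.
\end{proof}

The next theorem is proved in Section~\ref{sec:third}.

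\begin{theorem}\label{thm:third}
With probability one, for every $v$, every $v$-directed positive ancient solution equals $\alpha Z_{v-}+\beta Z_{v+}$ for some $\alpha,\beta\ge0$.
\end{theorem}

\begin{proof}[Derivation of Theorems~\ref{thm:all} and~\ref{thm:gibbs}]
Part 2 of Theorem~\ref{thm:all} follows from Lemma~\ref{lem:dir} and Theorem~\ref{thm:third}. For fixed $v$, the solutions $Z_{v\pm}$ are $v$-directed, so they equal $Z_v$ by Theorem~\ref{thm:BL}(d).

Part 3 for $v=0$ is then Theorem~\ref{thm:BL}(b). If $v\ne0$ and $w\in\DD(v)$, then $w+q-v\in\DD(q)$ for all $q$ close to $v$. For such rationals $q_1<v<q_2$, Lemma~\ref{lem:order} places $\Psi^{m,n}w$ between two sequences converging to $u_{q_1}$ and $u_{q_2}$. By Lemma~\ref{lem:compact}, subsequential limits exist and are global solutions between $u_{v-}$ and $u_{v+}$. Part~2 applies to them.

Let $\mu$ be a polymer measure with endpoint $(n,x)$, and let $\nu_N$ be the law of $\gamma_N$. For $N<m<n$, put
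\[
Z(m,y)=\int\frac{Z^{N,m}(z,y)}{Z^{N,n}(z,x)}\,\nu_N(dz).
\]
This does not depend on $N$, and $\gamma_m$ has density $Z(m,\cdot)Z^{m,n}(\cdot,x)$. So $Z(m,y)$ is finite for almost every $y$, and then for all $y$, because $e^{y^2/2}Z(m,y)$ is a Laplace transform. Thus $Z$ is a positive ancient solution, and $\mu$ follows its polymer from time $n-1$ on. By Lemma~\ref{lem:dir}, the slope exists $\mu$-almost surely. The conditional laws of $\mu$ given the slope are again polymer measures, and they come from directed solutions. Theorem~\ref{thm:third} now gives Theorem~\ref{thm:gibbs}.

For part 4, apply Theorem~\ref{thm:gibbs} to $\mu^Z_{0,0}$ and compare the densities of $\gamma_m$ for $m<0$.
\end{proof}

\section{Absence of a third solution}\label{sec:third}

For a positive solution $Z$, define the point
\[
J(t,x)=(u,e)=\Big(-\frac{\partial_xZ}{Z},\ \frac{\partial_{xx}Z}{2Z}\Big)\in\R^2 .
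\]
Between kicks, $e=\partial_t\ln Z$. The point of a mixture of solutions is a convex combination of their points. Let $J^N_v=(u^N_v,e^N_v)$ correspond to $Z^N_v$, where $t>N+1$.

\emph{The curve $v\mapsto J^N_v(t,x)$ is the graph of a convex function.} Indeed, let $t=m+s$ with $s\in(0,1]$, and let $\xi=x-\gamma_m$. Then $u=\langle\xi\rangle/s$ and $2e=\langle\xi^2\rangle/s^2-1/s$. The density of $\xi$ is totally positive in $(v,\xi)$. By the composition formula and the Vandermonde determinant, the determinant with rows $(1,\langle\xi\rangle,\langle\xi^2\rangle)$ is nonnegative for any $v_1<v_2<v_3$. This is the asserted convexity.

For a compact interval $I$, let $A^N_I(t,x)$ be the area of the convex hull of the arc $\{J^N_v(t,x):v\in I\}$. For an open interval $I$, let
\[
A_I(t,x)=\sup_{I'\subset I\text{ compact}}\ \liminf_{N\to-\infty}A^N_{I'}(t,x).
\]
The supremum over $I'$ makes $A_I$ covariant under space-time shifts. A shear by $c$ translates $I$ and acts on $J$ by the area-preserving map $(u,e)\mapsto(u-c,e-cu+c^2/2)$. So the law of $A_I(t,x)$ depends only on the length $|I|$ and the fractional part of $t$.

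\begin{lemma}\label{lem:area}
If $|I|=2\eps$ with $\eps\in(0,1)$ rational, then
\[
\int_0^1\E\min\big(1,A_I(s,0)\big)\,ds\le128\eps^2 .
\]
\end{lemma}

\begin{proof}[Derivation of Theorem~\ref{thm:third}]
A bounded set of velocities is covered by $O(1/\eps)$ open intervals of length $2\eps$. By Lemma~\ref{lem:area} and Fatou's lemma, almost surely, for almost every $(t,x)$,
\begin{equation}\label{eq:zeroarea}
\inf_{I\ni v}A_I(t,x)=0\quad\text{for all }v\in\R .
\end{equation}

Let $Z$ be $v$-directed, and let $I'\subset I$ be a compact neighborhood of $v$. The contribution to $Z$ of paths with $\gamma_N/N\in I'$ is a mixture of $Z^N_{v'}$, $v'\in I'$, and it converges to $Z$ as $N\to-\infty$. By Lemma~\ref{lem:compact}, the point $J(t,x)$ of $Z$ is a limit of points in the hulls of these arcs. So the points of any three $v$-directed solutions span a triangle of area at most $A_I(t,x)$. By \eqref{eq:zeroarea} and continuity, the Wronskian of $Z_{v-},Z,Z_{v+}$ in $x$ vanishes identically.

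If $v\notin\Ec$, then $Z$ is proportional to $Z_{v+}$ by Lemma~\ref{lem:dir}. If $v\in\Ec$, the Wronskian of $Z_{v-},Z_{v+}$ has no zeros. Hence $Z=\alpha Z_{v-}+\beta Z_{v+}$ at each time. Such a relation propagates forward, so the coefficients do not depend on time. They are nonnegative because $u_{v-}\le u\le u_{v+}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:area}]
We may take $I=(-\eps,\eps)$. Fix $N<-1$ and omit it from the notation for now. Let $U_v=-\ln Z^N_v$. For $|v|\le\eps$, put
\[
\phi_v=\partial_vU_v,\qquad D_v=U_v-U_{-\eps},\qquad D^-=U_{-\eps}-U_{-1},\qquad D^+=U_1-U_\eps .
\]
All these functions are nondecreasing in $x$. They are continuous across kicks, since a kick adds the same function to every $U_v$.

For $v_1<v_2$, Lemma~\ref{lem:order} shows that $U_{v_2}-U_{v_1}$ is an increasing bijection of $\R$ at each time. Its level lines are continuous curves $x=\chi(t)$. Between kicks, $\dot\chi=(e_{v_2}-e_{v_1})/(u_{v_2}-u_{v_1})$, which is the slope of a chord of our convex curve. Along such a line,
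\begin{equation}\label{eq:level}
\frac{d}{dt}\phi_v(t,\chi(t))=\dot\chi\,\partial_vu_v-\partial_ve_v .
\end{equation}
By convexity, this is nonpositive if $v_2\le v$ and nonnegative if $v\le v_1$.

For $T>0$, consider the region
\[
G_T=\{(t,x):\ t>0,\ D^-(t,x)<D^-(0,T),\ D^+(t,x)>D^+(0,-T)\}.
\]
It lies to the left of the level line of $D^-$ issued from $(0,T)$, and to the right of the level line of $D^+$ issued from $(0,-T)$. By \eqref{eq:level},
\[
\phi_v(0,-T)\le\phi_v\le\phi_v(0,T)\quad\text{on }G_T .
\]
Let $O_v=\phi_v(0,T)-\phi_v(0,-T)$. On $G_T$, the oscillation of $\phi_v$ is at most $O_v$, and that of $D_v$ is at most $\int_{-\eps}^vO_{v'}\,dv'$.

The area is $A^N_{[-\eps,\eps]}=\frac12\int_{-\eps}^\eps j_v\,dv$, where
\[
j_v=(u_v-u_{-\eps})\,\partial_ve_v-(e_v-e_{-\eps})\,\partial_vu_v\ge0 .
\]
By \eqref{eq:level}, $j_v/\partial_xD_v$ is the rate at which $\phi_v$ decreases along the level lines of $D_v$. Changing variables from $x$ to $D_v$ gives $\iint_{G_T}j_v\le O_v\int_{-\eps}^vO_{v'}\,dv'$. Therefore,
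\[
\iint_{G_T}A^N_{[-\eps,\eps]}\,dx\,dt\le\frac14\Big(\int_{-\eps}^\eps O_v\,dv\Big)^2=\frac14\Big(\int_{-T}^T(u_\eps-u_{-\eps})(0,x)\,dx\Big)^2 .
\]

Now let $N\to-\infty$. From here on, $D^\pm$, $G_T$ and $u_{\pm\eps}$ are built from the global solutions $Z_{\pm1},Z_{\pm\eps}$. By Fatou's lemma and Theorem~\ref{thm:BL}, almost surely,
\begin{equation}\label{eq:areabound}
\iint_{G_T}A_I\,dx\,dt\le(4\eps^2+o(1))T^2,\qquad T\to\infty .
\end{equation}

It remains to see that $G_T$ contains most of the box $B_T=(0,T/8]\times[-T/8,T/8]$. If the $Z_{-1}$-polymer from $(t,x)$ has $\gamma_0\le T/2$ with probability at least $1/2$, then \eqref{eq:mart} gives $D^-(t,x)\le D^-(0,T/2)+\ln2$. For large $T$ this is less than $D^-(0,T)$, because $D^-(0,x)/x\to1-\eps$. This polymer has slope $-1$, and $x+t\le T/4$ on $B_T$. By stationarity, the expected area of the part of $B_T$ where the condition fails is $o(T^2)$. The argument for $D^+$ is symmetric, so $\E|B_T\setminus G_T|=o(T^2)$.

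Together with \eqref{eq:areabound} and bounded convergence, this gives
\[
\E\iint_{B_T}\min(1,A_I)\le(4\eps^2+o(1))T^2 .
\]
Since $|B_T|=T^2/32$, the lemma follows by stationarity.
\end{proof}

\section{Concentration and straightness}\label{sec:straight}

From now on we assume (G). In this section and the next two, $Z$ is the solution with $Z(0,\cdot)\equiv1$, $u$ is its velocity, and $h=\ln Z$. We drop $Z$ from the notation for its polymer. Let $\Fc_s=\sigma(F_j:j<s)$, and let $\|\cdot\|_{\psi_2}$ be the sub-Gaussian norm.

We use two standard facts \cite{Led96}. First, a function of a Gaussian field that is $\sigma$-Lipschitz along the Cameron--Martin space differs from its mean by a variable with $\psi_2$-norm at most $C\sigma$. Second, if an event has probability at least $p<1/2$, then its enlargement by the Cameron--Martin ball of radius $2\sqrt{2\ln(1/p)}$ has probability at least $1-p$. We also recall that the Cameron--Martin norm $\|\varphi\|$ of a function on $\R$ satisfies
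\begin{equation}\label{eq:CM}
\Big(\int\varphi\,d\nu\Big)^2\le\|\varphi\|^2\iint R(x-x')\,\nu(dx)\nu(dx'),\qquad \|R*\psi\|^2\le\rho\int\psi^2 .
\end{equation}

Write $\nabla\ell_s=\ell_{s+1}-\ell_s$. If $\ell_n=0$, a change of variables gives
\begin{equation}\label{eq:shift}
\ln\big\langle e^{\sum_s\nabla\ell_s\nabla\gamma_s}\big\rangle_{n,x}=\frac12\sum_s(\nabla\ell_s)^2+\zeta,\qquad \zeta=h(n,x;F^\ell)-h(n,x;F).
\end{equation}
Suppose that $\ell_s\ne0$ for at most $m$ times $s\in[0,n)$. Given the potential at the other times, the two terms of $\zeta$ have the same law, and each is $\sqrt{mR(0)}$-Lipschitz. Hence $\|\zeta\|_{\psi_2}\le C\sqrt m$.

The exponent $3/4$ below is the one in \cite{Mej04} and \cite{BL19}. Deriving it from local shears follows the method of \cite{DEHP24}.

\begin{lemma}\label{lem:straight}
Uniformly in $n\ge1$ and $x$:
\begin{enumerate}[\rm1.]
\item under the averaged law $\E\langle\cdot\rangle_{n,x}$, $\|\gamma_n-\gamma_{n-m}\|_{\psi_2}\le Cm^{3/4}$ for $1\le m\le n$;
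\item $\|h(n,x+L)-h(n,x)\|_{\psi_2}\le CL^{2/3}$ for $1\le L\le n^{3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_m=\gamma_n-\gamma_{n-m}$, and for $2m\le n$ let $X_m=2Y_m-Y_{2m}$. Apply \eqref{eq:shift} with $\nabla\ell=\lambda m^{-1/4}$ on the last $m$ steps, $\nabla\ell=-\lambda m^{-1/4}$ on the preceding $m$ steps, and $\ell=0$ before that. Jensen's inequality gives
\[
\langle\exp(\lambda m^{-3/4}X_m)\rangle\le\exp(\lambda^2+\zeta/\sqrt m).
\]
The expectation of the right-hand side is at most $Ce^{\lambda^2}$ for all real $\lambda$, so $\|X_m\|_{\psi_2}\le Cm^{3/4}$. For $m>n/2$, the same argument with $\nabla\ell$ nonzero only on the last $m$ steps gives $\|Y_m\|_{\psi_2}\le Cm^{3/4}$. Since $Y_m=(Y_{2m}+X_m)/2$ and $2^{3/4}<2$, part~1 follows by downward induction.

For part 2, take $m=\lceil L^{4/3}\rceil$. Let $\ell$ vanish up to time $n-m$ and then grow linearly to $\ell_n=L$. Changing variables and using Jensen's inequality,
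\[
h(n,x+L;F)\ge h(n,x;F^\ell)-\frac Lm\langle Y_m\rangle_{n,x}-\frac{L^2}{2m},
\]
where the polymer is taken in the environment $F^\ell$. The last two terms and $h(n,x;F^\ell)-h(n,x;F)$ all have $\psi_2$-norm at most $CL^{2/3}$. The opposite bound is symmetric.
\end{proof}

In particular, $u(n,x)=\langle Y_1\rangle_{n,x}$ has bounded $\psi_2$-norm. Its mean is zero, since $h(n,\cdot)$ is stationary. By Theorem~\ref{thm:BL}(b) and shear invariance, $\E u_v(0,0)=v$. Since $x-u(n,x)=\langle\gamma_{n-1}\rangle_{n,x}$ is increasing in $x$, bounds on $u$ at integer points extend to all points.

\section{Superdiffusive coalescence}\label{sec:coal}

The goal of this section is to prove Theorem~\ref{thm:coal}. If there are many separated points, their polymers form narrow bundles of disjoint paths. We show that such a bundle cannot bend much. We then show that two neighbors in a bundle that does not bend are unlikely to both survive.

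Let $t$ be large. We say that an event is \emph{overwhelming} if its probability is $1-O(t^{-p})$ for every $p$, uniformly in $n\ge2t$. Put
\begin{gather*}
B=\lfloor\ln^2t\rfloor,\qquad \tau=\lfloor t/(4B)\rfloor,\qquad \theta=e^{-(\ln^2t)/5},\\
k=\lceil t^{0.1}\rceil,\qquad W=200\,t^{0.51},\qquad L=kW,\qquad \Lambda=t^{0.73}.
\end{gather*}
A \emph{block} is a time interval $[s_0,s_2]$ with $s_2=s_0+2\tau$ and midpoint $s_1$. We use $B$ consecutive blocks, the first of which starts at time $n-t+2$.

By Lemma~\ref{lem:straight}, it is overwhelming that, for all $s\in[n-t,n]$ and $x,x'\in[-3t,3t]$,
\begin{gather}
|u(s,x)|\le\ln t,\qquad |h(s,x)-h(s,x')|\le t^{0.42}\ \text{ if }|x-x'|\le L+1,\label{eq:good1}\\
\mu_{n,0}\{\gamma_s<-t\}\le1/4,\qquad \mu_{n,t}\{\gamma_s>2t\}\le1/4.\label{eq:good2}
\end{gather}
Let $p_x$ be the density of $\gamma_{s-1}$ under $\mu_{s,x}$. A direct computation gives
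\[
\int p_{x+a}^2/p_x=e^{a^2}Z(s,x+2a)Z(s,x)/Z(s,x+a)^2 .
\]
Let $V\le Z$ be a solution defined from time $s-1$ on. By \eqref{eq:mart}, \eqref{eq:good1} and the Cauchy--Schwarz inequality, for $x\in[-t,2t]$ and $|a|\le2r+2$,
\begin{equation}\label{eq:harnack}
(V/Z)(s,x)\le\theta\quad\Longrightarrow\quad(V/Z)(s,x+a)\le t^C\theta^{1/2}\le\theta^{1/3}.
\end{equation}

\subsection{Two lemmas and the proof of the theorem}
For a block, let $X=2\gamma_{s_1}-\gamma_{s_0}-\gamma_{s_2}$. A \emph{bent bundle} consists of points $y_1,\dots,y_k$ in a subinterval of $[-t,2t]$ of length $L$, and sets $S_1,\dots,S_k$ of paths on the block, such that:
\begin{itemize}
\item $\mu_{s_2,y_j}(S_j)\ge1/2$ for each $j$;
\item paths from different sets $S_j$ are more than $r$ apart at all times of the block;
\item either $X\ge\Lambda/2$ on all the sets $S_j$, or $X\le-\Lambda/2$ on all of them.
\end{itemize}

\begin{lemma}\label{lem:bundle}
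It is overwhelming that no block has a bent bundle.
\end{lemma}

Next, let $V,V'$ be solutions for $s\ge s_0$ whose values at time $s_0$ are $\Fc_{s_0}$-measurable and satisfy $V+V'\le Z$. Let $H_s$ be the convex hull of the set of $x$ where $\max(V,V')(s,x)>Z(s,x)/2$, and let $Q_s=\{x:V(s,x)\ge(1-\theta)Z(s,x)\}$. Denote by $\Bc$ the event that:
\begin{enumerate}[({B}1)]
\item each of $V/Z$ and $V'/Z$ is at least $1-\theta^2$ at some point at time $s_2$;
\item $|H_{s_1}|\le W$ and $\sum_{s_0\le s<s_1}|H_s|\le W\tau$;
\item $H_{s_2}\subset[c-\Lambda,c+\Lambda]$, where $c=2\inf H_{s_1}-\inf H_{s_0}$;
\item for $s_0\le s<s_1$, we have $V'\le\theta^{1/3}Z$ within distance $2r$ of $Q_s$.
\end{enumerate}

\begin{lemma}\label{lem:pair}
For all large $t$, uniformly in $V$ and $V'$, $\Pp(\Bc\mid\Fc_{s_0})\le0.6$.
\end{lemma}

\begin{proof}[Derivation of Theorem~\ref{thm:coal}]
Let $s_*=n-t+1$. Two disjoint intervals $I,I'\subset[-3t,3t]$ with integer endpoints define solutions $V,V'$ that start at time $s_*$ from $Z\mathbf1_I$ and $Z\mathbf1_{I'}$. There are $O(t^4)$ such pairs. By Lemma~\ref{lem:pair} and Azuma's inequality, it is overwhelming that
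\begin{equation}\label{eq:fewbad}
\text{for every such pair, $\Bc$ occurs in fewer than $3B/4$ blocks.}
\end{equation}
Assume \eqref{eq:good1}, \eqref{eq:good2}, \eqref{eq:fewbad} and the conclusion of Lemma~\ref{lem:bundle}. Suppose that $x_1<\dots<x_N$ in $[0,t]$ are pairwise separated, with $N\ge t^{0.49}$. We derive a contradiction in three steps.

\textbf{Step 1: intervals with integer endpoints.} The ratio $\pi_{x_{i+1}}/\pi_{x_i}$ is increasing, so the total variation distance between these laws is attained on a half-line. Hence there are disjoint intervals $I_1<\dots<I_N$ with $\pi_{x_i}(I_i)\ge1-2\theta^5$. Let
\[
f_i(s,x)=\mu_{s,x}\{\gamma_{n-t}\in I_i\},\qquad P_i(s)=\{x:f_i(s,x)>1/2\}.
\]
By stochastic monotonicity, $P_1(s)<\dots<P_N(s)$. By \eqref{eq:mart}, the polymer from $x_i$ is in $P_i(s)$ with probability close to $1$. So \eqref{eq:good2} shows that $P_1(s)$ has a point to the right of $-t$ and $P_N(s)$ has a point to the left of $2t$. After discarding the first and last index, all the sets $P_i(s)$ lie in $[-t,2t]$.

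At time $s_*$, the polymer from $x_i$ is in $\{f_i\ge1-\theta^2\}$ with probability at least $1-2\theta^3$. By \eqref{eq:harnack}, the $1$-neighborhood of this set lies in $P_i(s_*)$. So these sets can be enclosed in disjoint intervals $I_i'\subset[-t,2t]$ with integer endpoints.

We now redefine $f_i(s,x)=\mu_{s,x}\{\gamma_{s_*}\in I_i'\}$ and the sets $P_i(s)$ accordingly, and again discard the two extreme indices. As before, the sets $P_i(s)$ are ordered and lie in $[-t,2t]$. Since $f_i(n,x_i)\ge1-\theta^2$, \eqref{eq:mart} shows that $f_i$ is at least $1-\theta^2$ somewhere at each time.

\textbf{Step 2: a narrow pair in a narrow bundle.} Let $H_i(s)$ be the convex hull of $P_i(s)\cup P_{i+1}(s)$, and $\hat H_i(s)$ that of $P_i(s)\cup\dots\cup P_{i+k-1}(s)$. These are defined for at least $t^{0.49}/2$ indices $i$. We have $\sum_i|H_i(s)|\le6t$ and $\sum_i|\hat H_i(s)|\le3kt$. For each block, put
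\[
w_i=|H_i(s_1)|+\frac1\tau\sum_{s_0\le s<s_1}|H_i(s)|+\frac1k\sum_{j=0}^2|\hat H_i(s_j)| .
\]
Then $\sum_iw_i\le21t$. So for some $i$ the average of $w_i$ over the blocks is at most $42t^{0.51}$. For this $i$, we have $w_i\le W$ in at least $3B/4$ blocks.

\textbf{Step 3: $\Bc$ occurs in each of these blocks for the pair $I_i',I_{i+1}'$.} Condition (B1) was noted in Step~1, and (B2) follows from $w_i\le W$. Condition (B4) follows from \eqref{eq:harnack} applied to $Z-V$.

For $i\le j<i+k$, choose $y_j$ with $f_j(s_2,y_j)\ge1-\theta^2$. Let $S_j$ be the set of paths with $f_j(s,\gamma_s)\ge1-\theta$ throughout the block. By Doob's inequality, $\mu_{s_2,y_j}(S_j)\ge1-\theta$. By \eqref{eq:harnack}, paths from different sets $S_j$ are more than $r$ apart. At times $s_0,s_1,s_2$ all these paths lie in $\hat H_i$, which has length at most $L$. If (B3) failed, $X$ would have a constant sign on them, with $|X|\ge\Lambda-4L\ge\Lambda/2$. This would be a bent bundle. So (B3) holds, which contradicts \eqref{eq:fewbad}.
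\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:bundle}]
By a union bound and symmetry, it suffices to fix a block and an integer $y$, and to exclude bundles with $y_j\in[y,y+L+1]$ and $X\ge\Lambda/2$. Condition on $\Fc_{s_0}$, and let
\[
\Phi(F)=\max_{x\in[y,y+L+1]}h(s_2,x;F).
\]
Let $\ell_s=\frac{\Lambda}{4\tau}\min(s-s_0,s_2-s)$ on the block, and $\ell_s=0$ elsewhere. Let $m$ be a quantile of $\Phi$ at level $p=e^{-\ln^2t}$. With probability at least $1-p$, we have $\Phi(F)\ge m$. With probability at least $1-p$, the field $F^\ell$ is within Cameron--Martin distance $3\ln t$ of $\{\Phi\le m\}$. So it is overwhelming that there is $\varphi=(\varphi_s)_{s_0\le s<s_2}$ with
\begin{equation}\label{eq:iso}
\|\varphi\|\le3\ln t,\qquad \Phi(F^\ell+\varphi)\le\Phi(F).
\end{equation}

Suppose that there is a bent bundle, and let $\nu_j$ be $\mu_{s_2,y_j}$ conditioned on $S_j$. A change of variables gives
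\[
Z(s_2,y_j;F^\ell+\varphi)=Z(s_2,y_j;F)\Big\langle\exp\Big(\frac{\Lambda X}{4\tau}-\frac{\Lambda^2}{16\tau}-\sum_s\varphi_s(\gamma_s-\ell_s)\Big)\Big\rangle_{s_2,y_j}.
\]
Restrict the expectation to $S_j$, apply Jensen's inequality, and average over $j$. Using \eqref{eq:good1}, we get
\[
\Phi(F^\ell+\varphi)\ge\Phi(F)-t^{0.42}-\ln2+\frac{\Lambda^2}{16\tau}-\frac1k\sum_j\int\sum_s\varphi_s(\gamma_s-\ell_s)\,d\nu_j .
\]
At each time, the marginals of different $\nu_j$ are supported more than $r$ apart. So their average $\nu$ satisfies $\iint R\,d\nu\,d\nu\le R(0)/k$. By \eqref{eq:CM}, the last term is at most $\|\varphi\|\sqrt{2\tau R(0)/k}\le Ct^{0.45}\ln t$ in absolute value. Since $\Lambda^2/\tau\ge t^{0.46}$, this contradicts \eqref{eq:iso}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
All probabilities are conditional on $\Fc_{s_0}$. We construct a perturbation of $F$ that barely changes its law and that destroys $\Bc$.

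\textbf{Step 1: the perturbation.} Let $\delta=\delta_0/\sqrt{W\tau}$, where $\delta_0$ is a small constant. For $s_0\le s<s_1$, let $\psi_s$ be $\delta$ times the indicator of the $r$-neighborhood of $Q_s$, provided that $\sum_{s_0\le s'\le s}|H_{s'}|\le W\tau$. In all other cases let $\psi_s=0$. Put
\[
F^\#_s=F_s-R*\psi_s,
\]
and mark with $\#$ the solutions computed from $F^\#$. Since $R\ge0$, we have $Z^\#\ge Z$. On $\Bc$, for $s_0\le s<s_1$, the function $R*\psi_s$ equals $\rho\delta$ on $Q_s$ and vanishes beyond distance $2r$ from $Q_s$.

Each $\psi_s$ is $\Fc_s$-measurable. By induction, it is also a function of $(F^\#_j)_{j<s}$. By the Cameron--Martin formula and \eqref{eq:CM}, the relative entropy of the law of $F^\#$ with respect to that of $F$ is at most
\[
\tfrac12\rho\delta^2(W+2r)\tau\le\rho\delta_0^2 .
\]
By Pinsker's inequality, we can fix $\delta_0$ so that the total variation distance between these laws is at most $0.1$. Let $K=\rho\delta\tau$. Then $K\ge c't^{0.245}/\ln t$ for some $c'>0$.

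\textbf{Step 2: the second half of the block.} Write $\mathsf K=Z^{s_1,s_2}$. This kernel is independent of $\Fc_{s_1}$ and is not affected by the perturbation. If $H_{s_0}$ and $H_{s_1}$ are nonempty and bounded, let $a=\inf H_{s_1}$ and
\[
\Delta=\ln\frac{\mathsf K(a,c-\Lambda)\,\mathsf K(a+W,c+\Lambda)}{\mathsf K(a,c+\Lambda)\,\mathsf K(a+W,c-\Lambda)} .
\]
Otherwise let $\Delta=0$. By total positivity, $\Delta\ge0$, and on $\Bc$,
\begin{equation}\label{eq:rank}
\mathsf K(x,z)\mathsf K(x',y)\ge e^{-\Delta}\mathsf K(x,y)\mathsf K(x',z),\qquad x,x'\in H_{s_1},\quad y,z\in H_{s_2}.
\end{equation}
By shear invariance, $\E\ln\mathsf K(x,y)=\mathrm{const}-(x-y)^2/(2\tau)$. (This identity is used in the same way for non-crossing probabilities in \cite{DL15}.) The points $a$ and $c$ are $\Fc_{s_1}$-measurable, so
\[
\E\Delta\le2W\Lambda/\tau\le Ct^{0.24}\ln^2t .
\]
By Markov's inequality, $\Pp\{\Delta>K-2\}\to0$.

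\textbf{Step 3: if $F\in\Bc$ and $\Delta\le K-2$, then $F^\#\notin\Bc$.} Choose $y$ with $V(s_2,y)\ge(1-\theta^2)Z(s_2,y)$. By Doob's inequality, the polymer from $(s_2,y)$ stays in $Q_s$ throughout the block with probability at least $1/2$. The perturbation multiplies the weight of each such path by $e^K$. Hence
\begin{equation}\label{eq:gain}
\int_{H_{s_1}}Z^\#(s_1,x)\mathsf K(x,y)\,dx\ge\tfrac12e^KZ(s_2,y).
\end{equation}

Next, decompose the paths contributing to $V'^{\#}$ according to their first visit to the support of the perturbation. At such a visit, $V'\le\theta^{1/3}Z\le\theta^{1/3}Z^\#$ by (B4). Therefore, at time $s_2$,
\[
V'^{\#}\le V'+\tau\theta^{1/3}Z^\# .
\]
Suppose that $F^\#\in\Bc$. Then $V'^{\#}\ge(1-\theta^2)Z^\#$ at some point $(s_2,z)$. At this point,
\[
Z\ge V'\ge0.9\,Z^\#\ge0.9\,Z .
\]
So $z\in H_{s_2}$. By \eqref{eq:mart} and Markov's inequality,
\begin{equation}\label{eq:victim}
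\int_{H_{s_1}}Z(s_1,x')\mathsf K(x',z)\,dx'\ge0.8\,Z(s_2,z).
\end{equation}
Multiply \eqref{eq:rank} by $Z^\#(s_1,x)Z(s_1,x')$ and integrate over $x,x'\in H_{s_1}$. By \eqref{eq:gain} and \eqref{eq:victim},
\[
Z^\#(s_2,z)Z(s_2,y)\ge0.4\,e^{K-\Delta}Z(s_2,y)Z(s_2,z).
\]
Since $0.4e^2>1/0.9$, this is a contradiction.

The three steps give $\Pp(\Bc)-o(1)\le\Pp\{F^\#\notin\Bc\}\le1-\Pp(\Bc)+0.1$, and the lemma follows.
\end{proof}

\section{Jumps of the global solutions}\label{sec:jump}

Theorem~\ref{thm:jump} follows from the fact that the increments over two adjacent velocity intervals are rarely both large.

\begin{lemma}\label{lem:min}
For all $v\in\R$ and $\eps\in(0,1]$,
\[
\E\min\big(u_{v+\eps}(0,0)-u_v(0,0),\ u_v(0,0)-u_{v-\eps}(0,0)\big)\le C\eps^{1.01}.
\]
\end{lemma}

\begin{proof}[Derivation of Theorem~\ref{thm:jump}]
By stationarity, we may take $(n,x)=(0,0)$. Let $\nu$ be the Stieltjes measure of $v\mapsto u_{v+}(0,0)$. For a dyadic interval $I$, let $d(I)$ be the smaller of the $\nu$-masses of its two halves. Passing repeatedly to the heavier half, we obtain nested intervals whose intersection has at most one point. So the nonatomic part of $\nu(I)$ is at most $\sum_{I'\subset I}d(I')$, where the sum is over dyadic intervals.

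Apply this to the dyadic intervals of length $2^{-m}$ in a unit interval. By Lemma~\ref{lem:min}, the expected nonatomic mass is at most $C\sum_{j\ge m}2^j2^{-1.01j}$, which tends to $0$ as $m\to\infty$. So $\nu$ is purely atomic. It charges every interval, so $\Ec$ is dense.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:min}]
We may assume that $v=0$ and that $\eps$ is small. Let $f_\pm$ be the solution started from $e^{\mp\eps x}$ at time $0$, divided by $Z$. Then $f_+$ decreases in $x$ and $f_-$ increases. Put $a_\pm=\mp\partial_x\ln f_\pm>0$ and $t=\lceil\eps^{-1.985}\rceil$. By Theorem~\ref{thm:BL}(b) and Fatou's lemma, it suffices to show, for infinitely many $n$, that
\begin{equation}\label{eq:goal}
\E\min(a_+,a_-)(n,0)\le C\,(\eps^3t+t^{-0.51})\ln^2t .
\end{equation}

\textbf{Step 1: a monotone quantity.} For $c\in\R$, let
\[
m_s(c)=\inf_x\big(e^cf_+(s,x)+e^{-c}f_-(s,x)\big).
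\]
By \eqref{eq:mart}, $m_s(c)$ is nondecreasing in $s$, and $m_0(c)=2$. A spatial shift by $z$ changes $c$ by $\eps z$, so $\E\ln m_s(c)$ does not depend on $c$. By \eqref{eq:shift},
\[
\E\ln m_s(0)\le\E\ln(f_++f_-)(s,0)\le\eps^2s/2+C\sqrt s .
\]
Hence there are infinitely many $n\ge2t$ for which $\Gamma(c)=\ln(m_n(c)/m_{n-t}(c))\ge0$ satisfies $\E\Gamma(c)\le\eps^2t$. Fix such an $n$. Below, $f_\pm$ and $a_\pm$ are evaluated at time $n$.

\textbf{Step 2: a dichotomy.} Let $M=\ln^2t+4$ and $c(x)=\frac12\ln(f_-/f_+)(x)$. Suppose that $x<y<x'$, and that $\min(a_+,a_-)$ has integral $M$ over each of $[x,y]$ and $[y,x']$. We claim that either $x$ and $x'$ are separated, or $\Gamma\ge1$ on $[c(y)-1,c(y)+1]$.

Let $G=\sqrt{f_+(y)f_-(y)}$ and $|c-c(y)|\le1$. We have $e^cf_+\ge G/e$ to the left of $y$, and $e^{-c}f_-\ge G/e$ to the right of $y$. So $m_n(c)\ge G/e$. On the other hand, \eqref{eq:mart} gives
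\[
m_{n-t}(c)\int\min(\pi_x,\pi_{x'})\le e^cf_+(x')+e^{-c}f_-(x)\le2e^{1-M}G .
\]
If $x$ and $x'$ are not separated, then $m_n(c)/m_{n-t}(c)\ge e^2/2>e$, as claimed.

\textbf{Step 3: counting.} For a large integer $j$, let $Y=\int_0^{jt}\min(a_+,a_-)\,dx$. We can place $\lfloor Y/(2M)\rfloor$ consecutive triples $x<y<x'$ as in Step~2 in $[0,jt]$.

Consider first the triples with separated endpoints. By stochastic monotonicity, their left endpoints are pairwise separated. A window of length $t$ contains at most $1+\int a_+$ of them, where the integral is over the window. This bound has $L^2$-norm at most $Ct$. By Theorem~\ref{thm:coal}, the expected number of such triples is at most $Cjt^{0.49}$.

For the other triples, the intervals $[c(y)-1,c(y)+1]$ are disjoint, because $c'=(a_++a_-)/2$. Since $c(x)-\eps x$ is stationary, they all lie in $[-\eps jt,2\eps jt]$ on an event $E_j$ with $\Pp(E_j)\to1$. On $E_j$, their number is at most $\frac12\int_{-\eps jt}^{2\eps jt}\Gamma(c)\,dc$. Thus
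\[
\E[Y\mathbf1_{E_j}]\le2M\big(1+Cjt^{0.49}+\tfrac32j\eps^3t^2\big).
\]
The variables $Y/(jt)$ are uniformly integrable, being averages of a stationary integrable process. Dividing by $jt$ and letting $j\to\infty$, we obtain \eqref{eq:goal}.
\end{proof}

\section{Absence of bi-infinite polymer measures}\label{sec:bi}

Let $Z^*_{v\pm}$ be the global solutions for the time-reversed potential $(F_{-n})$, which also satisfies (G). For signs $\sigma,\sigma'$, put
\[
p_v(x)=Z_{v\sigma}(0,x)\,e^{-F_0(x)}\,Z^*_{(-v)\sigma'}(0,x).
\]

\begin{lemma}\label{lem:nonint}
With probability one, $\int p_v=\infty$ for all $v,\sigma,\sigma'$.
\end{lemma}

\begin{proof}[Derivation of Theorem~\ref{thm:bi}]
Suppose that $\mu$ is a bi-infinite polymer measure. Given $\gamma_0$, each half of the path follows a one-sided polymer measure. By Theorem~\ref{thm:gibbs}, both halves have finite slopes almost surely. By reverse martingale convergence, there are $K$ and a path with finite slopes along which
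\[
\mu\big(|\gamma_0|\le K\ \big|\ \gamma_j,\ |j|\ge n\big)
\]
has a positive limit as $n\to\infty$.

The conditional density of $\gamma_0$ is proportional to the product of $e^{-F_0}$, the point-to-point solution from $(-n,\gamma_{-n})$, and the time-reversed one from $(n,\gamma_n)$. By monotonicity, Theorem~\ref{thm:BL}(c) and Lemma~\ref{lem:compact}, the two normalized solutions converge along a subsequence to directed global solutions. By Fatou's lemma, the limiting product is integrable.

By Theorem~\ref{thm:third}, some product $Z_{v\sigma}e^{-F_0}Z^*_{v'\sigma'}$ is then integrable at time $0$. Its logarithm is $-(v+v')x+o(|x|)$, so $v'=-v$. This contradicts Lemma~\ref{lem:nonint}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nonint}]
Fix the signs, and restrict $v$ to a unit interval $I$ with integer endpoints. For $v\in\Ec$, let
\[
d_v[x,y]=\int_x^y(u_{v+}-u_{v-})(0,z)\,dz,\qquad S_\ell=\sum_{v\in\Ec\cap I}\min(1,d_v[0,\ell]).
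\]
Define $S^*_\ell$ in the same way for the reversed potential and the interval $-I$.

We first show that $\E S_\ell=o(\ell)$. For $v\in\Ec$, the infimum $\kappa$ of the increasing function $Z_{v-}/Z_{v+}$ does not depend on time, by Lemma~\ref{lem:order}. If $\kappa>0$, then $Z_{v-}-\kappa Z_{v+}$ is a positive global solution. It is dominated by $Z_{v-}$, so it is $v$-directed, which contradicts Theorem~\ref{thm:third}. Thus $\kappa=0$, and $d_v[-m,m]\to\infty$ as $m\to\infty$. Now write
\[
\min(1,d_v[0,\ell])=\sum_{j=0}^{\ell-1}\frac{d_v[j,j+1]}{\max(1,d_v[0,\ell])}.
\]
By stationarity, for every $m$,
\[
\limsup_{\ell\to\infty}\frac{\E S_\ell}{\ell}\le\E\sum_{v\in\Ec\cap I}\frac{d_v[0,1]}{\max(1,d_v[-m,m])}.
\]
Since $\E\sum_{v\in\Ec\cap I}d_v[0,1]\le1$, the right-hand side tends to $0$ as $m\to\infty$.

Let $\lambda_v$ be the probability measure on $[0,\ell]$ with density proportional to $p_v$. Multiplying a density by a function whose logarithm has oscillation $d$ moves the normalized measure by at most $\min(1,d)$ in total variation. By Theorem~\ref{thm:jump} and Fubini's theorem, the increments in $v$ of $\int_0^\ell u_{v\sigma}(0,x)\,dx$ are sums of the jumps $d_v[0,\ell]$. The same holds for the reversed potential. Since $\min(1,\cdot)$ is subadditive, for any $v_1<v_2<\dots$ in $I$,
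\begin{equation}\label{eq:var}
\sum_i\|\lambda_{v_{i+1}}-\lambda_{v_i}\|_{TV}\le S_\ell+S^*_\ell .
\end{equation}

Fix an integer $K$. Call an interval of length $2K$ \emph{heavy} if, for some $v\in I$, the function $p_v$ is integrable and has at least $3/4$ of its mass in that interval. All intervals of length $2K$ are heavy with the same probability $\beta$. Divide $[0,\ell]$, where $\ell=2Km$, into $m$ such intervals. The heavy ones give measures $\lambda_v$ at mutual distance at least $1/2$. By \eqref{eq:var}, their number is at most $1+2(S_\ell+S_\ell^*)$. Taking expectations gives $m\beta\le1+o(m)$, so $\beta=0$.

If some $p_v$ with $v\in I$ were integrable, then $[-K,K]$ would be heavy for some $K$. This proves the lemma.
\end{proof}

\end{document}
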